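\documentclass[11pt,a4paper]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{geometry}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\tdlc}{t.d.l.c$.$}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\W}{\mathrm{W}}
\renewcommand{\O}{\mathrm{O}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\mfF}{\mathfrak{F}}

\begin{document}

\title{Local Sylow theory and amenability\\ of simple locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

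\begin{abstract}
It is an open question whether a non-discrete, compactly generated, topologically simple, totally disconnected, locally compact group can be amenable. We prove that an amenable group of this kind has an open pro-$p$ subgroup for some prime $p$. The answer is therefore negative whenever two primes have infinite local Sylow subgroups. As applications, we extend the theorems of Thompson and Wielandt on point stabilisers to groups acting on amenable graphs with infinite stabilisers, and we show that a commensurated subgroup of infinite index in a finitely generated simple amenable group is virtually residually $p$.
\end{abstract}

\section{Introduction}

A local Sylow subgroup of a totally disconnected, locally compact (\tdlc{}) group $G$ is a Sylow subgroup of one of its open compact subgroups. Reid \cite{Rei} showed that the commensurator of a local $p$-Sylow subgroup is dense in $G$, and made it into a \tdlc{} group $G_{(p)}$, the $p$-localisation. The construction gives a new non-discrete group only if more than one prime is involved in $G$. We show here that for simple groups, the involvement of more than one prime has a global consequence: it rules out amenability.

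As in \cite{Rei}, we say $G$ has a property `locally' if all its open compact subgroups have that property. A subgroup is \emph{locally normal} if its normaliser is open. Subnormal subgroups are always understood to be joined to the ambient group by a finite chain of closed subgroups.

\begin{defn}Write $\mcS$ for the class of \tdlc{} groups that are non-discrete, compactly generated and topologically simple.\end{defn}

Infinite finitely generated simple groups can be amenable, by work of Juschenko and Monod \cite{JM}. Caprace, Reid and Willis ask whether the same is true of groups in $\mcS$ (\cite{CRW}, Question 2). They prove that the answer is no if $G$ has two non-trivial locally normal subgroups that commute, and this was extended beyond $\mcS$ by Caprace, Reid and Wesolek \cite{CRWe}. Those arguments use the action on the Stone space of the centraliser lattice, and give no information when that lattice is trivial. Our main result makes no assumption about centralisers.

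\begin{thm}\label{mainthm}Let $G \in \mcS$ be amenable. Then $G$ is locally virtually pro-$p$ for some prime $p$.\end{thm}

\begin{cor}\label{sylcor}Let $G \in \mcS$, and suppose there are two primes for which the local Sylow subgroups of $G$ are infinite. Then $G$ is not amenable, and neither is $G_{(p)}$ for any prime $p$.\end{cor}

We do not settle the question for groups that are locally virtually pro-$p$; that case remains open.

\

Thompson \cite{Tho} and Wielandt \cite{Wie} proved that a point stabiliser in a finite primitive group has a normal $p$-subgroup whose index is bounded in terms of any non-trivial subdegree. Versions for finite graphs were obtained by Gardiner \cite{Gar} for primitive local actions and by Spiga \cite{Spi} for semiprimitive ones. With infinite stabilisers these statements are false, as the automorphism group of a regular tree of valency at least $4$ shows. Theorem \ref{mainthm} implies that they survive on amenable graphs, that is, graphs with isoperimetric constant $0$.

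\begin{defn}Let $G$ act on a graph $\Gamma$. Write $G^{[k]}_x$ for the pointwise stabiliser of the ball of radius $k$ about the vertex $x$. A transitive permutation group is \emph{semiprimitive} if each of its normal subgroups is transitive or semiregular.\end{defn}

\begin{thm}\label{twthm}Let $\Gamma$ be a connected, locally finite, amenable graph, and let $G$ be a closed vertex-transitive subgroup of $\Aut(\Gamma)$ with infinite vertex stabilisers. Let $x$ and $y$ be adjacent vertices.
\begin{enumerate}[(i)]
\item If $G$ acts primitively on the vertices, then $G^{[3]}_x$ is a pro-$p$ group for some prime $p$.
\item If $G_x$ induces a semiprimitive group $F$ on the neighbours of $x$, then $G^{[1]}_x \cap G^{[1]}_y$ is a pro-$p$ group for some prime $p$, and a point stabiliser in $F$ has a non-trivial normal $p$-subgroup.\end{enumerate}\end{thm}

There is also a consequence for discrete groups.

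\begin{cor}\label{commcor}Let $\Delta$ be a finitely generated simple amenable group and let $\Lambda$ be a commensurated subgroup of infinite index. Then for some prime $p$, a subgroup of finite index in $\Lambda$ is residually a finite $p$-group.\end{cor}

\

The proof of Theorem \ref{mainthm} rests on a variant of the lower Fitting series.

\begin{defn}\label{resdef}Let $\mfF$ be the class of finite groups that are direct products of a nilpotent group and some non-abelian simple groups. Given a profinite group $A$, let $\R(A)$ be the intersection of the open normal subgroups $N$ such that $A/N \in \mfF$. Set $\R^0(A)=A$ and $\R^{n+1}(A) = \R(\R^n(A))$.\end{defn}

We use this series to measure how deeply a compact subgroup acts on distant points. For an amenable group, the measurements can be averaged at infinity, with the following result.

\begin{thm}\label{critthm}Let $G$ be an amenable \tdlc{} group, let $K$ be a non-trivial compact locally normal subgroup and let $g \in G$. Suppose that:
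\begin{enumerate}[(a)]
\item $gKg^{-1}$ is a subnormal subgroup of $\R(K)$;
\item for every $t \in G$, the group $K \cap tKt^{-1}$ contains a conjugate of $K$;
\item there are conjugates $K_1,\dots,K_n$ of $K$, and an open compact subgroup $V$ normalising each of them, such that $(K_1 \cap V) \cdots (K_n \cap V)$ is commensurated by $G$.\end{enumerate}
Then there is a continuous homomorphism $\chi: G \rightarrow \bR$ such that $\chi(g) \not= 0$.\end{thm}

In \S\ref{simplesec} we show that a counterexample to Theorem \ref{mainthm} would contain such a subgroup $K$. This is where a second prime is needed: it provides non-central chief factors.

Several of the tools are borrowed. Finding finitely many locally normal subgroups that lie below all others, up to conjugacy, follows the treatment of the centraliser lattice in \cite{CRW}. Moving a subnormal subgroup along a path, and Lemma \ref{wielem}, come from the Thompson--Wielandt theorems. The residuals in Definition \ref{resdef} and Lemma \ref{supplem} are of a kind familiar from the theory of formations (see \cite{DH}), and integrating a bounded cocycle against an invariant measure is a standard use of amenability.

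\section{Heights}

The class $\mfF$ is closed under quotients, normal subgroups and subdirect products. Moreover, a finite group that is the product of two normal $\mfF$-subgroups is in $\mfF$. Indeed, the two nilpotent factors generate a nilpotent normal subgroup by Fitting's theorem, the non-abelian simple factors generate a normal subgroup that is a direct product of non-abelian simple groups, and these two normal subgroups intersect trivially. In particular, for a profinite group $A$, the group $\R(A)$ is the smallest closed normal subgroup such that the quotient is pro-$\mfF$.

\begin{lem}\label{reslem}Let $A$ be a profinite group and let $n \ge 0$.
\begin{enumerate}[(i)]
\item Every open subgroup of $A$ contains $\R^m(A)$ for some $m$.
\item If $B$ is subnormal in $A$, then $\R^n(B)$ is subnormal in $\R^n(A)$.
\item If $A=BC$, where $B$ and $C$ are closed and normal, then $\R^n(A) = \R^n(B)\R^n(C)$.\end{enumerate}\end{lem}

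\begin{proof}(i) The operator $\R$ commutes with passing to quotients. A non-trivial finite group $F$ has a simple quotient, so $\R(F) \not= F$.

(ii) It is enough to consider $n=1$ and $B \unlhd A$. Then $B\R(A)/\R(A)$ is pro-$\mfF$, so $\R(B) \le \R(A)$. As $\R(B)$ is characteristic in $B$, it is normal in $\R(A)$.

(iii) The group $A/\R(B)\R(C)$ is a product of two closed normal pro-$\mfF$ subgroups, so $\R(A) \le \R(B)\R(C)$. The other inclusion holds by (ii). Now use induction on $n$.\end{proof}

\begin{defn}Let $G$ be a \tdlc{} group, let $U$ be an open compact subgroup and let $X = G/U$. The \emph{height} of a compact subgroup $A$ of $G$ at $y \in X$ is
\[ f_A(y) := \min \{ n \ge 0 \mid \R^n(A) \text{ fixes } y\}.\]
This is finite by Lemma \ref{reslem} (i). For functions $f,f': X \rightarrow \bZ$, write $f \preceq f'$ if $f-f'$ is bounded above, and $f \approx f'$ if $f-f'$ is bounded.\end{defn}

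\begin{lem}\label{heightlem}Let $A$ and $B$ be compact subgroups of $G$.
\begin{enumerate}[(i)]
\item We have $f_{tAt^{-1}}(ty) = f_A(y)$ for all $t \in G$ and $y \in X$. In particular, $f_A$ is invariant under the normaliser of $A$.
\item If $B$ is subnormal in $\R(A)$, then $f_B \le \max(f_A-1,0)$.
\item If $A$ and $B$ are commensurate, then $f_A \approx f_B$.
\item If $B \le A$ and $B$ is locally normal in $G$, then $f_B \preceq f_A$.
\item If $A$ is the product of closed normal subgroups $A_1,\dots,A_n$, then $f_A = \max_i f_{A_i}$.\end{enumerate}\end{lem}

\begin{proof}Part (i) is immediate, and parts (ii) and (v) follow from parts (ii) and (iii) of Lemma \ref{reslem} respectively.

(iii) Let $N$ be an open normal subgroup of $A$ and choose $m$ such that $\R^m(A) \le N$. By Lemma \ref{reslem} (ii) we have $\R^{n+m}(A) \le \R^n(N) \le \R^n(A)$ for all $n$, so $f_N \approx f_A$. Any open subgroup $C$ of $A$ contains such an $N$, and then $f_C \approx f_N \approx f_A$. Taking $C = A \cap B$ and using symmetry proves the claim.

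(iv) Let $V$ be an open compact subgroup normalising $B$. Then $B \cap V$ is normal in $A \cap V$, so $f_B \approx f_{B \cap V} \le f_{A \cap V} \approx f_A$.\end{proof}

\section{Averaging at infinity}

We use amenability in the following form: every continuous action of $G$ on a non-empty compact Hausdorff space preserves a Radon probability measure.

\begin{proof}[Proof of Theorem \ref{critthm}]Choose an open compact subgroup $U$ that does not contain $K$, and define heights on $X = G/U$. Let $J = (K_1 \cap V) \cdots (K_n \cap V)$, and write $K_i = t_iKt^{-1}_i$. Then $J$ is compact and normal in $V$. For $t \in G$, define
\[ c_t(y) := f_J(t^{-1}y) - f_J(y) = f_{tJt^{-1}}(y) - f_J(y).\]
Each function $c_t$ is bounded, since $J$ is commensurated, and
\begin{equation}\label{cocycle} c_{st}(y) = c_t(s^{-1}y) + c_s(y) \qquad (s,t \in G).\end{equation}
Set $\varphi := f_K - f_J$. Then for all $t \in G$,
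\begin{equation}\label{translate} f_{tKt^{-1}}(y) - f_J(y) = \varphi(t^{-1}y) + c_t(y).\end{equation}
By Lemma \ref{heightlem} (iii) and (v),
\begin{equation}\label{cover} f_J \approx \max_i f_{K_i}.\end{equation}
In particular $f_{K_1} \preceq f_J$, so $\varphi$ is bounded above by (\ref{translate}).

By (a) and Lemma \ref{heightlem} (ii),
\begin{equation}\label{drop} f_K(g^{-1}y) = f_{gKg^{-1}}(y) \le \max(f_K(y)-1,0) \qquad (y \in X).\end{equation}
Thus $f_K(gy) \ge f_K(y)+1$ whenever $f_K(y) \ge 1$. As $K$ moves the point $U \in X$, it follows that $f_K$ is unbounded, and hence so is $f_J$.

\

\emph{The invariant measure.} The subsets of $X$ whose setwise stabiliser is open form a Boolean algebra. Let $\Omega$ be its Stone space. Then $G$ acts continuously on $\Omega$, and $X$ has dense image in $\Omega$. A function $X \rightarrow \bZ$ that is invariant under an open subgroup extends, by taking limits along ultrafilters, to a continuous function $\Omega \rightarrow \bZ \cup \{\pm\infty\}$. We extend $f_J$, $\varphi$, the functions $c_t$ and the functions $f_{tKt^{-1}}-f_J$ in this way, keeping the same names. Since each $c_t$ is bounded, (\ref{cocycle}) and (\ref{translate}) hold on $\Omega$.

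Let $\Omega_\infty$ be the set of points at which $f_J$ takes the value $+\infty$. This set is closed; it is non-empty because $f_J$ is unbounded on $X$, and it is $G$-invariant because each $c_t$ is bounded. Let $\nu$ be a $G$-invariant Radon probability measure on $\Omega_\infty$, which we regard as a measure on $\Omega$. By (\ref{cocycle}),
\[ \chi(t) := \int c_t \, d\nu \]
defines a homomorphism $\chi: G \rightarrow \bR$. It vanishes on $V$, so it is continuous.

\

\emph{The function $\varphi$ is finite almost everywhere.} Let $S$ be the open set $\{\varphi > -\infty\}$. By (\ref{translate}), the set on which $f_{tKt^{-1}}-f_J$ is greater than $-\infty$ is $tS$. Given $t \in G$, use (b) to find $s \in G$ such that $sKs^{-1} \le K \cap tKt^{-1}$. Lemma \ref{heightlem} (iv) then gives
\[ sS \subseteq S \cap tS.\]
The sets $sS$, $S$ and $tS$ have the same measure, so $S$ and $tS$ differ by a null set. On the other hand, (\ref{cover}) shows that $\Omega = t_1S \cup \dots \cup t_nS$. Hence $\nu(S)=1$.

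\

\emph{The value of $\chi(g)$.} If $y \in X$ and $f_K(y) \ge 1$, then (\ref{translate}) and (\ref{drop}) give
\begin{equation}\label{ineq} \varphi(g^{-1}y) + c_g(y) \le \varphi(y) - 1.\end{equation}
At a point $\omega \in S \cap \Omega_\infty$, the function $\varphi$ is finite and $f_J$ is infinite, so the set $\{y \in X \mid f_K(y) \ge 1\}$ belongs to the ultrafilter $\omega$. Thus (\ref{ineq}) holds at $\omega$. Consequently the function $\psi := \varphi - \varphi \circ g^{-1}$ is defined and finite almost everywhere, and satisfies $\psi \ge 1 + c_g$ almost everywhere.

For $m \ge 1$, the function $\varphi_m := \max(\varphi,-m)$ is bounded, so $\psi_m := \varphi_m - \varphi_m \circ g^{-1}$ has integral $0$. Almost everywhere, we have $\psi_m \rightarrow \psi$ and
\[ \psi_m \ge \min(\psi,0) \ge \min(1+c_g,0).\]
The lower bound is a bounded function, so Fatou's lemma applies:
\[ 1 + \chi(g) \le \int \psi \, d\nu \le \liminf_{m \rightarrow \infty} \int \psi_m \, d\nu = 0.\]
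In particular $\chi(g) \not= 0$.\end{proof}

\section{Simple groups}\label{simplesec}

We need three known facts about the class $\mcS$.

\begin{thm}[Caprace--Reid--Willis: see \cite{CRW}, \S1]\label{crwthm}Let $G \in \mcS$.
\begin{enumerate}[(i)]
\item No non-trivial element of $G$ has open centraliser. In particular, every non-trivial locally normal subgroup is infinite.
\item If some non-trivial compact locally normal subgroup is pro-$p$, then $G$ is locally virtually pro-$p$.
\item If $G$ is amenable, then its centraliser lattice is trivial. Equivalently, any two non-trivial compact locally normal subgroups have non-trivial intersection.\end{enumerate}\end{thm}

The next lemma is also due to Caprace, Reid and Willis. We include the short proof.

\begin{lem}\label{joinlem}Let $G \in \mcS$ and let $K$ be a non-trivial compact locally normal subgroup. Then $K$ satisfies condition (c) of Theorem \ref{critthm}.\end{lem}

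\begin{proof}Let $U$ be an open compact subgroup. The conjugates of $K$ generate a dense subgroup, so together with $U$ they generate $G$. As $G$ is compactly generated, finitely many conjugates $K_1,\dots,K_n$ suffice. Each has only finitely many $U$-conjugates, so we may assume $U$ permutes $K_1,\dots,K_n$. Let $V$ be an open normal subgroup of $U$ normalising every $K_i$. Then $J = (K_1 \cap V) \cdots (K_n \cap V)$ is normal in $U$.

Let $k \in K_i$ and let $v \in J \cap k^{-1}Vk$. Then $kvk^{-1}v^{-1} \in K_i \cap V$, so $kvk^{-1} \in J$. Thus $J \cap k^{-1}Jk$ is open in $J$. The same holds with $k^{-1}$ in place of $k$, so $k$ commensurates $J$. Hence $G = \langle U,K_1,\dots,K_n \rangle$ commensurates $J$.\end{proof}

To obtain conditions (a) and (b), we move a subnormal subgroup to a place where it acts non-trivially on a small ball, and then show that this action forces it to contain one of finitely many fixed subgroups.

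\begin{lem}\label{movelem}Let $G$ be a closed group of automorphisms of a connected locally finite graph, and let $A$ be a subnormal subgroup of $G^{[1]}_x$.
\begin{enumerate}[(i)]
\item If $y$ is adjacent to $x$ and $A \le G^{[1]}_y$, then $A$ is subnormal in $G^{[1]}_y$.
\item If $A$ is non-trivial, there is a vertex $y$ such that $A$ is subnormal in $G^{[1]}_y$ and is not contained in $G^{[2]}_y$.\end{enumerate}\end{lem}

\begin{proof}(i) The group $G_x \cap G_y$ contains both $G^{[1]}_x$ and $G^{[1]}_y$ as normal subgroups. So $A$ is subnormal in $G_x \cap G_y$, and hence in any closed subgroup of it containing $A$.

(ii) Let $x = x_0,x_1,\dots,x_k$ be a shortest path from $x$ to a vertex moved by $A$. Then $k \ge 2$, and $A \le G^{[1]}_{x_i}$ for $i \le k-2$. Apply (i) repeatedly and take $y = x_{k-2}$.\end{proof}

\begin{lem}\label{supplem}Let $B$ be a profinite group and let $N$ be an open normal subgroup such that $B/N$ is not nilpotent. Then $B$ has a non-trivial closed normal subgroup that is contained in every subnormal subgroup $A$ of $B$ such that $AN=B$.\end{lem}

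\begin{proof}Fix a non-central chief factor $Y$ of $B/N$. If $C$ is a closed subgroup such that $CN=B$, then $C$ maps onto $B/N$, so $Y$ is also a non-central chief factor of $C$. Say a finite continuous quotient of $C$ is \emph{$Y$-free} if none of its chief factors is isomorphic to $Y$ as a $C$-group. By the Jordan--H\"{o}lder theorem, the kernels of $Y$-free quotients are closed under finite intersections. Let $\W(C)$ be the intersection of all of them. By compactness, if $D$ is an open normal subgroup of $C$, then $C/D$ is $Y$-free if and only if $\W(C) \le D$. In particular $\W(B) \not\le N$, so $\W(B)$ is non-trivial.

Suppose $C'$ is a closed normal subgroup of $C$ such that $C'N=B$. We claim that $\W(C) \le \W(C')$. Conjugation by an element of $C \cap N$ is an automorphism of $C'$ that leaves the action of $C'$ on $Y$ unchanged, so it preserves $\W(C')$. As $C = C'(C \cap N)$, we have $\W(C') \unlhd C$.

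Now let $D$ be an open normal subgroup of $C$ containing $\W(C')$, and take a chief series of $C/D$ through $C'D/D$. The factors above $C'D$ are centralised by $C'$, so they are not isomorphic to $Y$. A factor below $C'D$ that is $C$-isomorphic to $Y$ would be a chief factor of $C'/(C' \cap D)$ that is $C'$-isomorphic to $Y$, and there are none, since $\W(C') \le C' \cap D$. Thus $C/D$ is $Y$-free, so $\W(C) \le D$. Intersecting over all such $D$ proves the claim.

Applying the claim along a subnormal chain from $B$ down to $A$ gives $\W(B) \le \W(A) \le A$.\end{proof}

\begin{prop}\label{minprop}Let $G \in \mcS$, and suppose $G$ is not locally virtually pro-$p$ for any prime $p$. Then there are an open compact subgroup $U$, and a finite set $\mcW$ of non-trivial closed locally normal subgroups of $U$, such that every non-trivial compact locally normal subgroup of $G$ has a subnormal subgroup that is $G$-conjugate to a member of $\mcW$.\end{prop}

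\begin{proof}Let $\Gamma$ be a Cayley--Abels graph for $G$, that is, a connected locally finite graph on which $G$ acts vertex-transitively with open compact stabilisers. The action is faithful, since $G$ is topologically simple and not compact. Fix a vertex $x$, and write $U_k = G^{[k]}_x$ and $U = U_1$.

Let $F_k/U_k$ be the Fitting subgroup of $U/U_k$. The groups $F_k$ form a descending chain whose intersection is a pronilpotent closed normal subgroup of $U$. By Theorem \ref{crwthm} (ii), the intersection is trivial. Hence $F_j \le U_2$ for some $j \ge 2$. There are finitely many groups $B$ such that $U_j \le B \le U$ and $B/U_j$ is not nilpotent. For each of them, let $W_B$ be the subgroup given by Lemma \ref{supplem} with $N = U_j$, and let $\mcW$ be the set of these subgroups.

Let $L$ be a non-trivial compact locally normal subgroup of $G$. Choose an open subgroup $V_1$ of $U$ that is normalised by $L$, and then an open normal subgroup $V$ of $U$ that lies in $V_1$ and normalises $L$. Set $A = L \cap V$. Then $A$ is non-trivial by Theorem \ref{crwthm} (i), and
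\[ A \unlhd V \unlhd U, \qquad A \unlhd L \cap V_1 \unlhd L.\]
By Lemma \ref{movelem} and vertex-transitivity, some conjugate $A'$ of $A$ is subnormal in $U$ and not contained in $U_2$. Set $B = A'U_j$. Then $B/U_j$ is subnormal in $U/U_j$ and does not lie in the Fitting subgroup, so it is not nilpotent. Hence $W_B \le A'$, and $W_B$ is normal in $A'$ because it is normal in $B$. Conjugating back gives the required subnormal subgroup of $L$.\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]Suppose $G$ is amenable but is not locally virtually pro-$p$ for any $p$. Take $U$ and $\mcW$ as in Proposition \ref{minprop}, and let $V$ be an open normal subgroup of $U$ normalising every member of $\mcW$. By Theorem \ref{crwthm} (iii), the group
\[ L = V \cap \bigcap_{W \in \mcW} W\]
is non-trivial. It is normal in $V$, so $L \unlhd W \cap V \unlhd W$ for every $W \in \mcW$. By Proposition \ref{minprop}, $L$ has a subnormal subgroup conjugate to some $K \in \mcW$. Using the proposition a second time, we obtain:
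\begin{quote}$(*)$ Every non-trivial compact locally normal subgroup of $G$ has a subnormal subgroup that is conjugate to $K$.\end{quote}

For $t \in G$, the group $K \cap tKt^{-1}$ is locally normal, and non-trivial by Theorem \ref{crwthm} (iii). So $(*)$ gives condition (b) of Theorem \ref{critthm}. Condition (c) holds by Lemma \ref{joinlem}.

The group $\R(K)$ is characteristic in $K$, hence locally normal. Suppose it is trivial. Then $K$ is the direct product of a pronilpotent group and a Cartesian product of non-abelian finite simple groups. The pronilpotent factor is trivial by Theorem \ref{crwthm} (ii). Choose an open subgroup $V'$ of $G$ such that $K$ and $V'$ normalise each other and $K \not\le V'$. Then $K \cap V'$ is the product of all but finitely many of the simple factors of $K$. Its centraliser in $K$ is the product of the remaining factors, which is finite, non-trivial and normalised by $V'$. This contradicts Theorem \ref{crwthm} (i). Thus $\R(K)$ is non-trivial, and $(*)$ provides an element $g$ satisfying condition (a).

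By Theorem \ref{critthm}, there is a non-zero continuous homomorphism $G \rightarrow \bR$. Its kernel is a proper closed normal subgroup containing every compact subgroup of $G$. This is impossible, since $G$ is topologically simple and non-discrete.\end{proof}

\begin{proof}[Proof of Corollary \ref{sylcor}]A virtually pro-$p$ group has finite $q$-Sylow subgroups for all $q \not= p$, so $G$ is not amenable by Theorem \ref{mainthm}. The inclusion $G_{(p)} \rightarrow G$ is continuous and has dense image (\cite{Rei}, Theorem 1.2), so if $G_{(p)}$ were amenable then $G$ would be as well.\end{proof}

\begin{rem}(i) Compact generation is needed in Theorem \ref{mainthm}, as the following variant of an example in \cite{CRW}, \S1.1, shows. Partition $\bZ$ into infinitely many sets of size $3$ and infinitely many of size $5$. Choose a cycle on each part, and let $B$ be the closed subgroup of $\Sym(\bZ)$ that these cycles generate. Let $G = \Alt(\bZ)B$, where $\Alt(\bZ)$ is the finitary alternating group, and topologise $G$ so that $B$ is open and compact. Then $\Alt(\bZ)$ is dense and lies in every non-trivial normal subgroup, so $G$ is topologically simple. Also $G$ is amenable, being a directed union of compact subgroups. However, its local $3$-Sylow and $5$-Sylow subgroups are both infinite.

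(ii) If $G$ is locally virtually pro-$p$, then the heights $f_A$ are bounded, and the argument gives no information.\end{rem}

\section{Amenable graphs and commensurated subgroups}

To pass from simple groups to more general ones, we use the totally disconnected case of a theorem of Caprace and Monod.

\begin{thm}[\cite{CM} Theorem A]\label{cmthm}Let $G$ be a non-compact, compactly generated \tdlc{} group with no infinite discrete quotient. Then $G$ has a cocompact closed normal subgroup $N$ such that $N$ has no non-trivial discrete quotient, and such that the number of non-compact topologically simple quotients of $N$ is finite and non-zero.\end{thm}

Such an $N$ is compactly generated, being cocompact, so its simple quotients lie in $\mcS$. As usual, $\O_p(A)$ denotes the largest closed normal pro-$p$ subgroup of a profinite group $A$, and $\O^p(A)$ denotes the smallest closed normal subgroup with pro-$p$ quotient.

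\begin{prop}\label{coreprop}Let $G$ be an amenable, compactly generated \tdlc{} group that is neither compact nor discrete. Suppose every non-discrete closed normal subgroup of $G$ is cocompact. Then there is a prime $p$ such that $\O_p(U)$ is infinite for every open compact subgroup $U$.\end{prop}

\begin{proof}Open normal subgroups of $G$ are non-discrete, hence of finite index, so Theorem \ref{cmthm} applies. Let $N$ be as in that theorem, let $N/M_1$ be a non-compact topologically simple quotient, and let $M_1,\dots,M_m$ be the finitely many $G$-conjugates of $M_1$. The groups $N/M_i$ are isomorphic amenable groups in $\mcS$. By Theorem \ref{mainthm}, they are all locally virtually pro-$p$ for a single prime $p$.

The group $M = \bigcap_i M_i$ is normal in $G$ and not cocompact, so it is discrete. Thus the natural map from $N \cap U$ to $\prod_i N/M_i$ has finite kernel, and $N \cap U$ is virtually pro-$p$. It is also infinite, since $N$ has a non-discrete quotient. Hence $\O_p(N \cap U)$ is an infinite normal pro-$p$ subgroup of $U$.\end{proof}

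\begin{lem}[Wielandt]\label{wielem}Let $S$ be a subnormal subgroup of a profinite group $A$. Then $\O_p(A)$ normalises $\O^p(S)$.\end{lem}

\begin{proof}There is a subnormal chain from $S$ to $S\O_p(A)$, and all its factors are pro-$p$. Hence $\O^p(S) = \O^p(S\O_p(A))$.\end{proof}

\begin{proof}[Proof of Theorem \ref{twthm}]The group $G$ is compactly generated, and it is neither compact nor discrete. Since $\Gamma$ is amenable, so is $G$, by a theorem of Soardi and Woess \cite{SW}.

Let $N$ be a non-discrete closed normal subgroup of $G$. In case (i), $N$ is vertex-transitive. In case (ii), $N \cap G^{[1]}_x$ is non-trivial, so there is a vertex $v$ such that some element of $N_v$ fixes one neighbour of $v$ and moves another. By semiprimitivity, $N_v$ is transitive on the neighbours of $v$. The same then holds at every vertex, so $N$ has at most two orbits on vertices. In both cases $N$ is cocompact.

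By Proposition \ref{coreprop}, there is now a prime $p$ such that the groups $Q_v := \O_p(G^{[1]}_v)$ are non-trivial. Suppose $Q_v \le G^{[2]}_v$ for one, and hence every, vertex $v$. Then Lemma \ref{movelem} (i) gives $Q_v \le Q_u$ whenever $u$ and $v$ are adjacent. So $Q_v$ does not depend on $v$ and fixes every vertex, which is absurd. Thus each $Q_v$ moves a vertex at distance $2$ from $v$.

(i) Choose $u$ at distance $2$ from $x$ such that $Q_u$ moves $x$. By two applications of Lemma \ref{movelem} (i), $G^{[3]}_x$ is subnormal in $G^{[1]}_u$. By Lemma \ref{wielem}, $\O^p(G^{[3]}_x)$ is normalised by $\langle G_x,Q_u \rangle$, which is equal to $G$ by primitivity. A normal subgroup of $G$ that fixes a vertex is trivial, so $G^{[3]}_x$ is pro-$p$.

(ii) Here $G$ is arc-transitive, so for adjacent vertices $u$ and $v$, the group $Q_u$ acts non-trivially on the neighbours of $v$. It is a normal pro-$p$ subgroup of $G_u \cap G_v$, which proves the assertion about $F$. Let $Y_v$ be the group generated by the $Q_u$ for $u$ adjacent to $v$. Then $Y_v$ is normal in $G_v$ and is not semiregular on the neighbours of $v$, so it is transitive on them.

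Let $E = G^{[1]}_x \cap G^{[1]}_y$. If $v \in \{x,y\}$ and $u$ is adjacent to $v$, then
\[ E \unlhd G^{[1]}_v \unlhd G_u \cap G_v, \qquad Q_u \le \O_p(G_u \cap G_v).\]
By Lemma \ref{wielem}, $\O^p(E)$ is normalised by $\langle Y_x,Y_y \rangle$. This group is edge-transitive and $\O^p(E)$ fixes both $x$ and $y$, so $\O^p(E)$ is trivial.\end{proof}

\begin{proof}[Proof of Corollary \ref{commcor}]We may assume $\Lambda$ is infinite. As $\Delta$ is simple, it acts faithfully on $\Delta/\Lambda$. Let $G$ be its closure in $\Sym(\Delta/\Lambda)$. Then $G$ is a non-compact, compactly generated \tdlc{} group in which $\Lambda$ has open compact closure. An open normal subgroup of $G$ meets $\Lambda$ non-trivially, so it contains $\Delta$ and is equal to $G$. Thus $G$ has no non-trivial discrete or compact quotient, and by Theorem \ref{cmthm} it has a quotient $H \in \mcS$.

The image of $\Delta$ in $H$ is dense, so $H$ is amenable and $\Delta$ embeds in $H$. The image of $\Lambda$ lies in an open compact subgroup of $H$, and this subgroup is virtually pro-$p$ by Theorem \ref{mainthm}.\end{proof}

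\end{document}
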